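\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\uu}{\mathfrak{u}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Ind}{Ind}
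\DeclareMathOperator{\Res}{Res}

\title[Hodge classes for the Jacquet--Langlands transfer]{Hodge classes for the Jacquet--Langlands transfer between orthogonal Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X_1$ and $X_2$ be compact orthogonal Shimura varieties of the same odd dimension~$n$, attached to any two quadratic spaces with the same signatures over a totally real field. We construct Hecke-equivariant morphisms of rational Hodge structures $H^n(X_1)\to H^n(X_2)$. They realize the Jacquet--Langlands transfer, in any prescribed Hodge type, for a Zariski dense set of cuspidal representations of $\GL_{n+1}$. In particular, there are infinitely many pairs of holomorphic $n$-forms on the two towers with equal Hecke eigenvalues and equal periods. The morphisms come from the cohomology of a non-Hermitian locally symmetric space of signature $(2n,4)$.
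\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theory of Kudla and Millson \cite{KM}, which grew out of the work of Hirzebruch and Zagier \cite{HZ}, turns modular forms into cohomology classes on the locally symmetric spaces of $\mathrm O(p,q)$. Injectivity theorems for this lift were proved by Bruinier and Funke \cite{BF} and by Bruinier \cite{Br}. Metzler and Zuffetti \cite{MZ} treated a large class of lattices in every signature; see \cite{LZZ} for totally real fields. In the other direction, Bergeron, Millson and M\oe glin \cite{BMM1} showed that theta lifts account for the cohomology of small degree.

These results describe the part of the cohomology that is governed by special cycles. On an orthogonal Shimura variety of dimension $n$, most of the cohomology lies instead in degree~$n$ and comes from tempered automorphic representations. A basic question about this part is whether its Hodge structure is determined by the Hecke eigenvalues, or depends on the quadratic space as well.

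Kottwitz's conjectural description of the $\ell$-adic cohomology \cite{Ko}, together with the Tate conjecture, predicts the first answer. The Jacquet--Langlands transfer between two such varieties should be induced by an algebraic cycle, and hence by a Hodge class on their product. For Shimura curves this follows from Faltings' isogeny theorem. Ichino and Prasanna \cite{IP} constructed the Hodge class for quaternionic Shimura varieties of any dimension, that is, for inner forms of $\GL_2$. We know of no result in the literature for orthogonal groups of higher rank.

In this paper we construct such classes in every odd dimension. The tool is the cohomology of orthogonal spaces of general signature: although the statement concerns two algebraic varieties, the classes come from a manifold that is not Hermitian.

Let $F\neq\QQ$ be a totally real field with ad\`ele ring $\A$, and let $v_0$ be a real place of $F$. Let $n\geq3$ be odd, and put $N=n+2$. For $i=1,2$, let $V_i$ be a quadratic space over $F$ that has signature $(n,2)$ at $v_0$ and is positive definite at the other real places. We assume no other relation between $V_1$ and $V_2$. Let $G_i=\SO(V_i)$, and let $\D_i$ be the space of oriented negative definite planes in $V_i\otimes_{v_0}\RR$. For a neat compact open subgroup $K_i\subset G_i(\A_f)$, the quotient
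\[
X_i=G_i(F)\backslash\big(\D_i\times G_i(\A_f)/K_i\big)
\]
is a smooth projective variety of dimension $n$. At almost all places both groups are the split group $\SO_N$, with dual group $\Sp_{n+1}(\CC)$. At these places the same Hecke operators act on $X_1$ and on $X_2$. If $\Pi$ is a cuspidal automorphic representation of $\GL_{n+1}(\A)$, we write $H^*(X_i)[\Pi]$ for the subspace of $H^*(X_i,\CC)$ on which the Hecke algebra at almost every $v$ acts through the Satake parameter of $\Pi_v$.

\begin{defi}
A \emph{Jacquet--Langlands morphism} is a morphism of rational Hodge structures $\xi\colon H^n(X_1,\QQ)\to H^n(X_2,\QQ)$, for some levels $K_1$ and $K_2$, that commutes with the Hecke operators at almost all places. We say that $\Pi$ is \emph{realized in type $(a,n-a)$} if some such $\xi$ is non-zero on $H^{a,n-a}(X_1)[\Pi]$.
\end{defi}

\begin{thm}\label{thm:main}
Let $0\le a\le n$. Infinitely many cuspidal representations $\Pi$ of $\GL_{n+1}(\A)$ are realized in type $(a,n-a)$.

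More precisely, let $S$ be a finite set of finite places and $u\notin S$ a further finite place, such that $G_1$ and $G_2$ are split at all of them. For $v\in S$, let $\rho_v$ be an irreducible supercuspidal representation of $\SO_N(F_v)$. Consider the cuspidal $\Pi$ such that
\begin{enumerate}[label=(\roman*)]
\item $\Pi$ is realized in type $(a,n-a)$,
\item $\Pi_v$ is the transfer of $\rho_v$ for every $v\in S$,
\item $\Pi_u$ is unramified.
\end{enumerate}
Their Satake parameters at $u$ are Zariski dense in the variety of semisimple conjugacy classes of $\Sp_{n+1}(\CC)$.
\end{thm}

Theorem \ref{thm:main} falls short of the full prediction. We do not show that every $\Pi$ occurring on both varieties is realized, nor that a given $\Pi$ is realized in all types at once. We also do not show that our classes are algebraic or Galois invariant.

The proof uses the endoscopic classification \cite{Ar}, in the forms given in \cite{Ta}, \cite{Is} and \cite{Sh}. The results left open in \cite{Ar} are supplied by the preprints \cite{AGIKMS} and \cite{HD}.

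\subsection{Overview of the proof}
Let $V=V_1\oplus V_2$, $G=\SO(V)$ and $H=G_1\times G_2$. The space $V$ has signature $(2n,4)$ at $v_0$. It gives rise to a tower $Y$ of compact locally symmetric spaces, and to a totally geodesic map
\[
\iota\colon X_1\times X_2\longrightarrow Y.
\]
When no level is specified, cohomology means the direct limit over all levels.

The special cycles of $Y$ pull back to sums of products of special cycles, so they do not relate the middle cohomology of the two factors. We use other classes, which we call \emph{Ikeda classes}. They have degree $2n$ and Arthur parameter $\tau[N]$, where $\tau$ is a dihedral Hilbert modular form of weight $N$. For $\gamma\in H^{n,n}(X_1\times X_2)$, let $\gamma_a$ denote its component in
\[
\bigoplus_b H^{a,b}(X_1)\otimes H^{n-a,n-b}(X_2).
\]

\begin{thm}\label{thm:ikeda}
After rescaling $V_2$ by a suitable totally positive number, the Ikeda classes form a non-zero $G(\A_f)$-stable subspace $\I\subset H^{2n}(Y,\CC)$ with the following properties.
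\begin{enumerate}[label=(\roman*)]
\item The space $\I$ is spanned by rational classes.
\item Every class in $\iota^*\I$ is of type $(n,n)$.
\item For every $0\le a\le n$, the map $\alpha\mapsto\big((\iota^*g\alpha)_a\big)_{g\in G(\A_f)}$ is injective on $\I$.
\end{enumerate}
\end{thm}

Part (ii) holds because Ikeda classes are invariant under one of the two normal subgroups $\SU(2)$ of $\SO(4)$. This subgroup contains the circle that defines the complex structure of $X_1\times X_2$. Hecke operators cannot distinguish the two subgroups, so they do not suffice for (i). We separate the two kinds of classes by the cup product with a characteristic class of $Y$. For (iii) we average over Hecke translates. This reduces the claim to the non-vanishing of an integral over $\SO(2n)\times\SO(4)$, which we show to be non-zero and independent of $a$. Theorem \ref{thm:main} then follows from the local theory of the doubling method.

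Several of these ideas have precedents. Ichino and Prasanna \cite{IP} also embed a product in a larger space, which for them is a Shimura variety, and isolate a non-tempered representation in its cohomology. Ikeda \cite{Ik} first used restrictions of his lifts as kernel functions; see also \cite{At} and \cite{GS}. The link between $\SU(2)$-invariance and Hodge type is familiar from hyperk\"ahler geometry \cite{Ve}. Characteristic classes are used to cut out rational subspaces in \cite{BMM2}. The averaging argument follows Burger--Sarnak \cite{BS} and Venkataramana \cite{Vn}.

\subsection{Geometric consequences}
For a holomorphic $n$-form $\omega$ on $X_i$, let $T(\omega)$ be the smallest rational Hodge substructure of $H^n(X_i,\QQ)$ whose complexification contains $\omega$.

\begin{cor}\label{cor:periods}
For each of the infinitely many $\Pi$ realized in type $(n,0)$, there are non-zero holomorphic forms $\omega_i\in H^{n,0}(X_i)[\Pi]$ and an isomorphism of rational Hodge structures $T(\omega_1)\to T(\omega_2)$ that maps $\omega_1$ to $\omega_2$. In particular,
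\[
\Big\{\int_c\omega_1 : c\in H_n(X_1,\QQ)\Big\}=\Big\{\int_c\omega_2 : c\in H_n(X_2,\QQ)\Big\}.
\]
\end{cor}

These coincidences are not explained by Shimura subvarieties.

\begin{cor}\label{cor:special}
Suppose that $G_1$ and $G_2$ are not isomorphic over $F$. Then the Hodge class of a Jacquet--Langlands morphism that is non-zero on $H^{n,0}(X_1)$ is not a linear combination of classes of special subvarieties of $X_1\times X_2$.
\end{cor}

\section{The forms of Ikeda type}\label{sec:forms}

In this section we work on the symmetric space of $\SO(2n,4)$. We introduce a space $W$ of alternating forms on its tangent space, and prove the three local statements behind Theorem~\ref{thm:ikeda}.

Let $\D$ be the space of oriented negative definite $4$-planes in $V\otimes_{v_0}\RR$. For $z_i\in\D_i$, let $j_i$ be the rotation of $z_i$ by $\pi/2$. The $4$-plane $z=z_1\oplus z_2$ carries the two complex structures
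\[
j=(j_1,j_2)\qquad\text{and}\qquad J=(j_1,-j_2).
\]
We orient $z$ by means of $J$. This defines an equivariant map $\iota\colon\D_1\times\D_2\to\D$.

We now fix base points $z_1$ and $z_2$. The stabilizer of $z$ is $K_\infty=\SO(z^\perp)\times\SO(z)$, and the tangent space of $\D$ at $z$ is $\pp=z^\perp\otimes z$. Let $\zeta_i$ be a unitary complex coordinate on $(z_i,j_i)$. Choose an orthonormal basis of $z^\perp$ whose first $n$ vectors belong to $V_1\otimes_{v_0}\RR$ and whose last $n$ vectors belong to $V_2\otimes_{v_0}\RR$. Then $\pp$ becomes the space of complex $2n\times2$ matrices. The tangent space of $\D_1\times\D_2$ is
\[
\pp_H=\Big\{\begin{pmatrix}x_1&0\\0&x_2\end{pmatrix}: x_1,x_2\in\CC^n\Big\},
\]
and its complex structure is induced by $j$.

Let $A\subset (z^\perp_\CC)^*$ and $B\subset z_\CC^*$ be maximal isotropic subspaces. Then $A\otimes B$ is a subspace of $\pp_\CC^*$ of dimension $2n$. We write $\beta_{A,B}$ for a unit vector in the line $\bigwedge^{2n}(A\otimes B)$. The subspaces $A$ form two orbits under $\SO(z^\perp)$, and the subspaces $B$ form two orbits under $\SO(z)$. We call $B$ \emph{positive} if it lies in the orbit of $B_0=\langle\zeta_1,\bar\zeta_2\rangle$, the space of $J$-linear forms.

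\begin{defi}
The space $W\subset\bigwedge^{2n}\pp_\CC^*$ of \emph{forms of Ikeda type} is the span of all $\beta_{A,B}$ with $B$ positive.
\end{defi}

The line through $\beta_{A,B}$ is stable under a parabolic subgroup of the complexification of $K_\infty$, so it generates an irreducible representation. The four orbits of pairs $(A,B)$ give the four distinct highest weights $(2,\dots,2,\pm2;\,n,\pm n)$. Thus $W$ is a sum of two non-isomorphic irreducible representations of $K_\infty$.

\subsection{The Hodge type}

\begin{lemma}\label{lem:type}
The restriction of every $\beta\in W$ to $\pp_H$ is of type $(n,n)$.
\end{lemma}

\begin{proof}
The group $\SU(z,J)$ acts on $B_0$ with determinant $1$, so it fixes every $\beta_{A,B_0}$. It is normal in $K_\infty$, and therefore acts trivially on $W$. It contains the circle $e^{\theta j}$, whose eigenvalues on $B_0$ are $e^{\pm i\theta}$. This circle acts on $\pp_H$ by complex scalars, and a $2n$-form fixed by it is of type $(n,n)$.
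\end{proof}

\subsection{A characteristic form}
Let $e$ and $p_1$ be the invariant Euler and Pontryagin forms of the tautological oriented bundle of rank $4$ on $\D$. We put
\[
\Omega=(p_1+e)\wedge e^{n-1},
\]
which is a form of degree $4n$. Each pair $(A,B)$ determines an orthogonal complex structure on $V\otimes_{v_0}\RR$, whose space of complex linear forms is $A\oplus B$. Let $L_{A,B}\cong\mathrm U(n,2)$ be its centralizer. The orbit $\D_{A,B}=L_{A,B}\cdot z$ has real dimension $4n$.

\begin{lemma}\label{lem:omega}
The restriction of $\Omega$ to $\D_{A,B}$ vanishes if and only if $B$ is positive.
\end{lemma}

\begin{proof}
On $\D_{A,B}$ the tautological bundle underlies a complex bundle of rank $2$. Let $c_1$ and $c_2$ be its Chern forms. Then $p_1=c_1^2-2c_2$ and $e=\pm c_2$, with the sign $+$ exactly when $B$ is positive.

The forms $c_1$ and $c_2$ satisfy the same homogeneous relations as the Chern classes of the tautological bundle on the compact dual $\mathrm{Gr}(2,n+2)$. There $c_2^{n-1}$ is the class of $\mathrm{Gr}(2,3)\cong\mathbb P^2$, on which both $c_1^2$ and $c_2$ have degree $1$. Hence $c_1^2c_2^{n-1}=c_2^n\ne0$. It follows that $\Omega$ restricts to $0$ if $e=c_2$, and to $-2c_2^n$ if $e=-c_2$.
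\end{proof}

\subsection{A mean value formula}
For $\beta\in W$, let $\beta_a$ be the part of $\beta|_{\pp_H}$ that has degree $a$ in the holomorphic differentials $dx_1$. Fix a positive volume form $\mathrm{vol}$ on $\pp_H$, and define a sesquilinear form $Q_a$ on $W$ by
\[
\beta_a\wedge\overline{\beta'}|_{\pp_H}=Q_a(\beta,\beta')\cdot\mathrm{vol}.
\]

\begin{prop}\label{prop:mean}
There is a constant $c\neq0$ such that
\[
\int_{K_\infty}Q_a(k\beta,k\beta)\,dk=c\,\|\beta\|^2
\]
for all $\beta\in W$ and all $0\le a\le n$.
\end{prop}

Write $n=2r+1$. The proof needs the following case of an identity of Macdonald \cite{Ma}. For variables $w_0,\dots,w_r$ we put
\[
R(t)=\frac{w_0-t}{w_0-1}\prod_{k=1}^r\frac{(w_0-tw_k)(w_0-tw_k^{-1})}{(w_0-w_k)(w_0-w_k^{-1})}.
\]

\begin{lemma}\label{lem:macdonald}
The average of $R(t)$ over all permutations and inversions of $w_0,\dots,w_r$ equals $(1+t+\dots+t^n)/(n+1)$.
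\end{lemma}

\begin{proof}
We may assume that $t$ and the $w_k$ are generic. Let $\mathcal W=\{w_0^{\pm1},\dots,w_r^{\pm1}\}$, a set with $n+1$ elements. The translates of $R$ are indexed by the element $w\in\mathcal W$ that takes the place of $w_0$. We denote them by $R_w$. Consider the rational function
\[
f(y)=\frac{(y-t)(y+1)}{y\,(y^2-t)}\prod_{w\in\mathcal W}\frac{y-tw}{y-w}.
\]
The residue of $f(y)\,dy$ is $(1-t)R_w$ at $w\in\mathcal W$, it is $t^{n+1}$ at $0$, and it is $-1$ at $\infty$. If $y^2=t$, then the product over $\mathcal W$ equals $t^{r+1}$, and $(y-t)(y+1)=(1-t)y$. So the residues at $\pm\sqrt t$ cancel. The residue theorem gives $(1-t)\sum_wR_w=1-t^{n+1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mean}]
By Schur's lemma it suffices to compute the mean of $Q_a(\beta_{A,B},\beta_{A,B})$, where $B$ runs over the positive subspaces and $A$ runs over one of the two orbits. We must show that this mean is non-zero and depends neither on $a$ nor on the orbit. Below, $\kappa_1,\kappa_2,\kappa_3$ are non-zero constants that depend only on $n$ and on $\mathrm{vol}$.

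\emph{The integrand.} Outside a set of measure zero, $A$ is the row space of a matrix $Z=(1_n\ \ ig)$ with $g\in\mathrm O(n,\CC)$. The two orbits correspond to the two values of $\det g$. The group $\SU(z,j)$ acts transitively on the positive subspaces, so
\[
B=\big\langle\, s_1\zeta_1+s_2\zeta_2,\ \overline{-\bar s_2\zeta_1+\bar s_1\zeta_2}\,\big\rangle,
\]
with $(s_1,s_2)$ uniformly distributed on the unit sphere of $\CC^2$.

The resulting basis of $A\otimes B$ restricts on $\pp_H$ to the entries of $s_1x_1+is_2gx_2$ and the complex conjugates of the entries of $-\bar s_2x_1-i\bar s_1\bar gx_2$. The wedge product of this basis has norm proportional to $\det(ZZ^*)=\det(1+gg^*)$. Only the first $n$ of these forms involve $dx_1$. Therefore, for $\beta=\beta_{A,B}$,
\begin{equation}\label{eq:generating}
\sum_{a=0}^n t^aQ_a(\beta,\beta)=\kappa_1\frac{\det M_t\cdot\overline{\det M_1}}{\det(1+gg^*)^2},
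\qquad
M_t=\begin{pmatrix}ts_11_n&is_2g\\-\bar s_21_n&-i\bar s_1\bar g\end{pmatrix}.
\end{equation}
The two left blocks of $M_t$ are scalar, and $\bar gg^{-1}=\overline{gg^*}$. Hence
\[
\det M_t=i^n\det g\cdot\det\big(|s_2|^2-t\,|s_1|^2\,\overline{gg^*}\big).
\]
The matrix $gg^*$ is positive Hermitian and orthogonal, so its eigenvalues are of the form $1,w_1^{\pm1},\dots,w_r^{\pm1}$ with $w_k>0$. Put
\[
w_0=\frac{|s_2|^2}{|s_1|^2},\qquad \mu_k=\frac{w_k-1}{w_k+1}\quad(0\le k\le r).
\]
For $w>0$ and $\mu=(w-1)/(w+1)$ we have $(|s_2|^2-|s_1|^2w)/(1+w)=(\mu_0-\mu)/2$. So the right-hand side of \eqref{eq:generating} equals
\begin{equation}\label{eq:integrand}
\kappa_2\,R(t)\,\mu_0^2\prod_{k=1}^r(\mu_0^2-\mu_k^2)^2.
\end{equation}

\emph{The measure.} The variable $\mu_0=|s_2|^2-|s_1|^2$ is uniformly distributed on $[-1,1]$.

The tangent space at $A$ to its orbit is $\bigwedge^2A^*$. In the basis given by the rows of $Z$, a variation $dg$ corresponds to the alternating matrix $dZ\cdot Z^t=-dg\cdot g^{-1}$. Passing to an orthonormal basis of $A$ multiplies real volumes by $\det(ZZ^*)^{-(n-1)}$. The invariant measure on the orbit is therefore $\det(1+gg^*)^{-2r}$ times a Haar measure of $\mathrm O(n,\CC)$.

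Write $w_k=e^{2y_k}$. By the integration formula for the Cartan decomposition of $\SO(n,\CC)$, the density of $(y_1,\dots,y_r)$ on either orbit is proportional to
\[
\prod_{1\le k<l\le r}\sinh^2(y_k-y_l)\sinh^2(y_k+y_l)\prod_{k=1}^r\frac{\sinh^2y_k}{\cosh^{4r}y_k}.
\]
We now substitute $\mu_k=\tanh y_k$, using $dy_k=\cosh^2y_k\,d\mu_k$ and
\[
\sinh(y_k-y_l)\sinh(y_k+y_l)=(\mu_k^2-\mu_l^2)\cosh^2y_k\cosh^2y_l.
\]
The total exponent of $\cosh y_k$ is $4(r-1)+2+2-4r=0$. The density of $(\mu_1,\dots,\mu_r)$ on $[-1,1]^r$ is thus proportional to $\prod_k\mu_k^2\prod_{k<l}(\mu_k^2-\mu_l^2)^2$.

\emph{The integral.} Combining this with \eqref{eq:integrand}, we find that the mean of \eqref{eq:generating} is
\[
\kappa_3\int_{[-1,1]^{r+1}}R(t)\prod_{k=0}^r\mu_k^2\prod_{0\le k<l\le r}(\mu_k^2-\mu_l^2)^2\;d\mu_0\cdots d\mu_r.
\]
The weight multiplying $R(t)$ is non-negative. It is invariant under permutations and sign changes of all $r+1$ variables, that is, under permutations and inversions of $w_0,\dots,w_r$. By Lemma \ref{lem:macdonald}, the integral is a positive multiple of $1+t+\dots+t^n$.
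\end{proof}

\section{The injectivity of the restriction}\label{sec:inj}

In this section we prove parts (ii) and (iii) of Theorem \ref{thm:ikeda}. They hold for all closed forms of Ikeda type, and their proof does not use the endoscopic classification.

For a neat compact open subgroup $K\subset G(\A_f)$, let $Y=G(F)\backslash(\D\times G(\A_f)/K)$. Since $V$ is anisotropic, $G(F)\backslash G(\A)$ is compact. A differential form on $Y$ is a smooth function
\[
\alpha\colon G(F)\backslash G(\A)\longrightarrow{\textstyle\bigwedge^*}\pp_\CC^*
\]
that satisfies $\alpha(xk)=k^{-1}\alpha(x)$ for $k\in K_\infty$, and is right invariant under $K$ and under $G(F_v)$ for the real places $v\neq v_0$. The group $G(\A_f)$ acts by right translation on the forms of all levels. We say that $\alpha$ is \emph{of Ikeda type} if it takes values in $W$.

\begin{thm}\label{thm:inj}
Let $\alpha$ be a closed form of Ikeda type on $Y$. Then $\iota^*\alpha$ is of type $(n,n)$. If $\alpha\neq0$, then for every $0\le a\le n$ and every finite place $w$ there exists $g\in G(F_w)$ such that $[\iota^*g\alpha]_a\ne0$.
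\end{thm}

\begin{proof}
The first assertion follows from Lemma \ref{lem:type}.

Let $g\in G(F_w)$ and $\gamma=\iota^*g\alpha$. This form is closed and of pure type, hence $\bar\partial$-closed. Let $\gamma_a$ be its part of holomorphic degree $a$ along $X_1$. The operator $\bar\partial$ preserves this degree. So $\gamma_a$ is $\bar\partial$-closed, and its Dolbeault class is $[\gamma]_a$. If this class vanishes, then $\int\gamma_a\wedge\bar\gamma=0$ by Stokes' theorem. Put $\Psi(x)=Q_a(\alpha(x),\alpha(x))$. Up to a positive factor, $\int\gamma_a\wedge\bar\gamma$ equals
\begin{equation}\label{eq:period}
\int_{H(F)\backslash H(\A)}\Psi(hg)\,dh.
\end{equation}
We assume that \eqref{eq:period} vanishes for all $g\in G(F_w)$, and derive a contradiction.

We may suppose that $K=K_wK^w$. Let $\nu$ be a symmetric, bi-$K_w$-invariant probability measure on $G(F_w)$ whose support is compact and generates the group. Put
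\[
(\mathsf T\Psi)(x)=\int\Psi(xg)\,d\nu(g).
\]
By the mean ergodic theorem, the functions $\Psi_l=\frac1l\sum_{k=1}^l\mathsf T^k\Psi$ converge in $L^2$ to $\mathsf P\Psi$, where $\mathsf P$ is the orthogonal projection onto the $G(F_w)$-invariant functions. The operator $\mathsf T$ commutes with right translations at the real places and does not increase the supremum norm. So the $\Psi_l$ are bounded and equicontinuous on the compact manifold $G(F)\backslash G(\A)/K$, and they converge uniformly. Thus $\mathsf P\Psi$ is continuous, and by our assumption
\begin{equation}\label{eq:zero}
\int_{H(F)\backslash H(\A)}\mathsf P\Psi(h)\,dh=0.
\end{equation}

Let $G'$ be the image of $\Spin(V)(\A)$ in $G(\A)$. It is a normal subgroup and contains $K_\infty$. The space $V$ is isotropic at $w$, since $\dim V\geq5$. By strong approximation, every continuous $G(F_w)$-invariant function on $G(F)\backslash G(\A)$ is invariant under $G'$. In particular, $\mathsf P\Psi$ equals its own average over $K_\infty$. This averaging commutes with $\mathsf P$, so Proposition \ref{prop:mean} gives
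\[
\mathsf P\Psi=c\cdot\mathsf P\big(\|\alpha\|^2\big).
\]
The function $\mathsf P(\|\alpha\|^2)$ is continuous, non-negative, $G'$-invariant and not identically zero. Moreover $G(\A)=H(\A)G'$, because the spinor norm has the same image on $G_1(\A)$ as on $G(\A)$. Hence this function has positive integral over $H(F)\backslash H(\A)$. Since $c\neq0$, this contradicts \eqref{eq:zero}.
\end{proof}

\section{The rationality of the Ikeda classes}\label{sec:rat}

In this section we construct the space $\I$ and prove that it is defined over $\QQ$. We write $N=2m+1$, and denote by $q_v$ the order of the residue field at a finite place $v$.

\subsection{The Arthur parameter}
Rescaling $V_2$ by a totally positive element of $F$ changes neither $G_2$ nor $X_2$. We use this freedom as follows. Let $E=F(\sqrt{-\det V})$ be the discriminant field of $V$. It is a CM extension of $F$, because $\det V$ is totally positive.

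\begin{lemma}\label{lem:E}
Let $\Sigma$ be a finite set of finite places at which $G_1$ and $G_2$ are split. After rescaling $V_2$, every place of $\Sigma$ splits in $E$, and $G$ is quasi-split at every finite place.
\end{lemma}

\begin{proof}
Since $N$ is odd, rescaling $V_2$ by $\lambda$ multiplies $\det V$ by $\lambda$ modulo squares. So every CM extension of $F$ can occur as $E$. Choose $E$ to be split at $\Sigma$, and non-split at the finite places where $G_1$ or $G_2$ is not split.

Let $v$ be a finite place. If $E_v$ is a field, then the anisotropic kernel of $V_v$ has dimension $2$, so $G$ is quasi-split at $v$. If $v$ splits in $E$, then each $V_{i,v}$ is a sum of hyperbolic planes and one line. The two lines span a plane of trivial discriminant, which is hyperbolic.
\end{proof}

From now on we assume that $V_2$ has been rescaled in this way. Let $\mathcal X$ be the set of characters $\chi$ of $E^\times\A^\times\backslash\A_E^\times$ whose component at each infinite place is $x\mapsto(x/\bar x)^{\pm m}$.

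Some $\chi\in\mathcal X$ is unramified at $\Sigma$. Indeed, let $E^1$ be the torus of elements of norm one. The product of $E^1(F\otimes_\QQ\RR)$ with the maximal compact subgroups of $E^1(F_v)$, for $v\in\Sigma$, embeds as a compact subgroup of $E^1(F)\backslash E^1(\A)$. Any character of this subgroup extends to the whole group, and we compose the extension with $x\mapsto x/\bar x$.

For $\chi\in\mathcal X$, let $\tau_\chi$ be its automorphic induction to $\GL_2(\A)$. It is cuspidal and of orthogonal type, and its central character is the quadratic character $\eta$ of $E/F$. Hence $\psi_\chi=\tau_\chi[N]$ is a discrete Arthur parameter of $G$. Its Satake parameter at an unramified place $v$ is
\begin{equation}\label{eq:satake}
c(\tau_{\chi,v})\otimes\mathrm{diag}(q_v^m,q_v^{m-1},\dots,q_v^{-m})\in\GL_{2N}(\CC).
\end{equation}
At each real place, its infinitesimal character consists of the numbers $\pm m+k$ with $|k|\le m$. This is the infinitesimal character of the trivial representation.

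Ta\"ibi \cite{Ta} proved Arthur's multiplicity formula, up to the outer automorphism at each place, for special orthogonal groups that are quasi-split at all finite places and have discrete series at all real places. It applies to representations with regular algebraic infinitesimal character. We need the following special case.

\begin{thm}[Arthur, Ta\"ibi]\label{thm:taibi}
Let $\chi\in\mathcal X$. Consider the irreducible summands $\pi$ of $L^2(G(F)\backslash G(\A))$ that have the infinitesimal character of the trivial representation, and whose Satake parameters in the standard representation are given by \eqref{eq:satake} at almost all places.
\begin{enumerate}[label=(\roman*)]
\item For every such $\pi$, the restriction of $\pi_{v_0}$ to the identity component is a sum of modules $A_\qq$ with Levi subgroup isomorphic to $\mathrm U(n,2)$.
\item There exists such a $\pi$ that is spherical at every finite place which splits in $E$ and at which $\chi$ is unramified.
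\end{enumerate}
\end{thm}

To deduce this from the general formula, note that the Satake parameters determine the Arthur parameter by \cite{JS}. The packets at the real places are those of Adams and Johnson \cite{AJ}, and they are non-empty. Their Levi subgroups are dual to the centralizer of $\psi_\chi(\CC^\times)$, which is $\GL_N(\CC)$. This gives (i). The packet at a finite place contains the associated $L$-packet by \cite[Proposition 7.4.1]{Ar}. So it is non-empty, and it has a spherical member at the places named in (ii). Finally, $\psi_\chi$ has a single summand, so its global component group is trivial and every member of the global packet occurs. This gives (ii).

\subsection{The rational structure}
For $\chi\in\mathcal X$, let $\J_\chi\subset H^{2n}(Y,\CC)$ be the contribution to Matsushima's formula of the representations $\pi$ considered in Theorem \ref{thm:taibi}. Put $\J=\sum_\chi\J_\chi$.

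\begin{defi}
The space $\I$ of \emph{Ikeda classes} consists of the classes in $\J$ whose harmonic representative is of Ikeda type.
\end{defi}

We recall the following facts from \cite[Section 3]{VZ}. Let $\qq=\mathfrak l\oplus\uu$ be a $\theta$-stable parabolic subalgebra, let $d=\dim(\uu\cap\pp_\CC)$, and let $\varepsilon$ span $\bigwedge^d(\uu\cap\pp_\CC)$. The relative Lie algebra cohomology of $A_\qq$ in degree $d+k$ is $\mathrm{Hom}_{K_\infty}(\bigwedge^{d+k}\pp_\CC,A_\qq)$. An element of this space is determined by its values on $\varepsilon\wedge\bigwedge^k(\mathfrak l\cap\pp_\CC)$. For $k=0$ the space is a line, and its elements factor through the irreducible representation generated by $\varepsilon$, which occurs once in $\bigwedge^d\pp_\CC$.

In our case the Levi subgroup is $L_{A,B}$, and $\uu\cap\pp_\CC$ is dual to $A\otimes B$, for some pair $(A,B)$. Thus $d=2n$. The harmonic $2n$-forms attached to $A_\qq$ take values in the representation generated by $\beta_{A,B}$. They are of Ikeda type exactly when $B$ is positive.

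\begin{prop}\label{prop:rational}
The space $\I$ is spanned by classes in $H^{2n}(Y,\QQ)$. For every $\pi$ as in Theorem \ref{thm:taibi}, there is a $G(\A_f)$-equivariant embedding $\pi_f\to\I$.
\end{prop}

\begin{proof}
An element of $G(F_{v_0})$ that reverses the orientations of both $z$ and $z^\perp$ exchanges the two orbits of subspaces $B$. It also permutes the constituents of $\pi_{v_0}$. So one of these constituents has $B$ positive. Since $\pi$ is trivial at the other real places, this proves the second assertion.

Next we show that $\J$ is defined over $\QQ$. The half sum of the positive roots of $G$ is a character of a maximal torus, so the Satake isomorphism is defined over $\QQ$. The coefficients of the characteristic polynomial of a Satake parameter are therefore eigenvalues of Hecke operators with rational coefficients. The characters in $\mathcal X$ are algebraic, and $\mathrm{Aut}(\CC)$ permutes their finite parts. By \eqref{eq:satake}, it also permutes the spaces $\J_\chi$. Hence $\J$ is stable under $\mathrm{Aut}(\CC)$, and so is spanned by rational classes.

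The form $\Omega$ represents a rational class on $Y$. It therefore suffices to prove that
\begin{equation}\label{eq:kernel}
\I=\{\alpha\in\J:\alpha\cup[\Omega]=0\}.
\end{equation}
The cup product with an invariant form respects Matsushima's decomposition, so we may check this on a single module $A_\qq$. Let $\alpha\colon\bigwedge^{2n}\pp_\CC\to A_\qq$ be a non-zero $K_\infty$-homomorphism, so that $\alpha(\varepsilon)\neq0$. Let $y$ span the line $\bigwedge^{4n}(\mathfrak l\cap\pp_\CC)$. The class of $\alpha\wedge\Omega$ is determined by its value on $\varepsilon\wedge y$.

The center of $L_{A,B}$ fixes $\Omega$ and acts trivially on $\mathfrak l$. It acts on $\uu$ by a non-trivial character. Hence $\Omega$ vanishes on any wedge of vectors from $\mathfrak l\cap\pp_\CC$ and $\uu\cap\pp_\CC$ that involves a vector of the second kind. It follows that
\[
(\alpha\wedge\Omega)(\varepsilon\wedge y)=\alpha(\varepsilon)\,\Omega(y).
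\]
By Lemma \ref{lem:omega}, this vanishes if and only if $B$ is positive. This proves \eqref{eq:kernel}.
\end{proof}

Proposition \ref{prop:rational} and Theorem \ref{thm:inj} together prove Theorem \ref{thm:ikeda}.

\section{The Jacquet--Langlands transfer}\label{sec:JL}

In this section we determine the Hecke eigenvalues that occur in the restriction of an Ikeda class. We then prove Theorem \ref{thm:main} and its corollaries.

\subsection{The restriction at split places}
Let $\chi$ and $\pi$ be as in Theorem \ref{thm:taibi}(ii). We call a finite place $v$ \emph{good} if it splits in $E$, if $\chi$ is unramified at $v$, and if $G_1$ and $G_2$ are split at~$v$. At a good place we have $V_{2,v}\cong-V_{1,v}$, and we identify both groups with $\SO_N(F_v)$. Recall that every irreducible smooth representation of an odd special orthogonal group over $F_v$ is self-dual.

\begin{lemma}\label{lem:local}
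Let $v$ be a good place.
\begin{enumerate}[label=(\roman*)]
\item As a representation of $H(F_v)$, the space $\pi_v$ contains the two-sided regular representation on $C_c^\infty(\SO_N(F_v))$.
\item Let $\sigma_1$ and $\sigma_2$ be irreducible and spherical. If $\mathrm{Hom}_{H(F_v)}(\pi_v,\sigma_1\boxtimes\sigma_2)\ne0$, then $\sigma_1\cong\sigma_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi_v$ be the component of $\chi$ at one of the two places above $v$. By \eqref{eq:satake}, the representation $\pi_v$ is the spherical constituent of the unitarily induced representation $I=\Ind_P^{G(F_v)}(\chi_v\circ\det)$. Here $P$ is the stabilizer of a maximal isotropic subspace in one of the two families.

The representation $I$ is irreducible. Indeed, its completion is $L^2(\bar U)$, where the opposite unipotent radical $\bar U$ is the space of alternating $N\times N$ matrices. An operator that commutes with $\bar U$ is a Fourier multiplier. If it also commutes with the Levi subgroup $\GL_N(F_v)$, then it is scalar, because this group has an orbit of full measure on the dual of $\bar U$. Thus $\pi_v=I$.

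We now use the filtration of the doubling method, as in \cite{KR}. A maximal isotropic subspace of $V_v$ meets $V_{1,v}$ and $V_{2,v}$ in subspaces $U_1$ and $U_2$ of a common dimension $t$, with $0\le t\le m$. It is determined by these and by an anti-isometry $U_1^\perp/U_1\to U_2^\perp/U_2$. By Witt's theorem, the orbits of $H(F_v)$ on $P\backslash G(F_v)$ are indexed by $t$. Hence $I$ has a finite filtration with quotients
\[
I_t=\Ind_{P_t\times P_t}^{H(F_v)}\big(\nu_t\boxtimes\nu_t\boxtimes C_c^\infty(\SO_{N-2t}(F_v))\big).
\]
Here $P_t\subset\SO_N(F_v)$ has Levi subgroup $\GL_t\times\SO_{N-2t}$, and $\nu_t$ is a character of $\GL_t(F_v)$. It is the same on both factors, since the stabilizer and the inducing character are symmetric in $U_1$ and $U_2$. The open orbit gives the subrepresentation $I_0$, which proves (i).

Let $\mathfrak z$ be an element of the Bernstein center of $\SO_N(F_v)$. On representations of the form $\Ind(\nu_t\boxtimes\,\cdot\,)$ it acts through an element $\mathfrak z_t$ of the Bernstein center of $\SO_{N-2t}(F_v)$. By self-duality, the left and right actions of $\mathfrak z_t$ on the regular representation agree. So $\mathfrak z\otimes1-1\otimes\mathfrak z$ vanishes on every $I_t$, and is nilpotent on $I$. In (ii), the representations $\sigma_1$ and $\sigma_2$ therefore have the same cuspidal support. Since both are spherical, they are isomorphic.
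\end{proof}

\subsection{The proof of the main theorem}
We use the following facts about $G_1$ and $G_2$. Part~(i) follows from \cite{Is} and \cite{Sh}, and part (ii) is the global theorem of \cite{Is} for generic parameters.

\begin{thm}[Arthur, Ishimoto, Shin]\label{thm:odd}
There is a finite set of places $\Sigma_0$, depending only on $G_1$ and $G_2$, with the following property. Let $\sigma$ be an irreducible summand of $L^2(G_i(F)\backslash G_i(\A))$.
\begin{enumerate}[label=(\roman*)]
\item There is a parameter $\psi=\Pi^{(1)}[d_1]\boxplus\dots\boxplus\Pi^{(l)}[d_l]$ of dimension $n+1$, with self-dual cuspidal $\Pi^{(k)}$, whose Satake parameter is that of $\sigma_v$ at every $v\notin\Sigma_0$ where $\sigma_v$ is spherical.
\item If all $d_k$ equal $1$, then $\sigma_v$ lies in the local packet of $\psi_v$ at every place $v$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
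Let $f$ be a non-zero regular function on the variety of semisimple conjugacy classes of $\Sp_{n+1}(\CC)$. We must find $\Pi$ that satisfies (i)--(iii) and whose Satake parameter at $u$ is not a zero of $f$.

\emph{Step 1: the choice of an Ikeda class.} By \cite{JiS}, there are supercuspidal representations of $\SO_N$ over a $p$-adic field whose transfer to $\GL_{n+1}$ is supercuspidal. After enlarging $S$, we may assume that $\rho_{v_1}$ is of this kind for some $v_1\in S$.

Choose a finite place $u_1\notin S\cup\{u\}\cup\Sigma_0$ at which both groups are split, and put $\Sigma=S\cup\{u,u_1\}$. By Section \ref{sec:rat}, we may choose $E$, $\chi$ and $\pi$ so that every place of $\Sigma$ is good. For an element of $\Sp_{n+1}(\CC)$ with eigenvalues $x_1,\dots,x_{n+1}$, put
\[
\delta=\prod_{k\neq l}(x_k-q_{u_1}x_l).
\]
This is a non-zero regular class function.

Using Lemma \ref{lem:local}(i), we choose a non-zero pure tensor $\varphi=\otimes\varphi_v\in\pi_f$ whose components at $\Sigma$ are the following elements of $C_c^\infty(\SO_N(F_v))$. For $v\in S$, the vector $\varphi_v$ is a matrix coefficient of $\rho_v$. The vectors $\varphi_u$ and $\varphi_{u_1}$ are the spherical Hecke functions with Satake transforms $f$ and $\delta$.

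Let $\alpha_\varphi\in\I$ be the image of $\varphi$ under the embedding of Proposition \ref{prop:rational}. We apply Theorem~\ref{thm:inj} to its harmonic representative, at a finite place $w\notin\Sigma$. After translating $\varphi$ at $w$, the class $\gamma=\iota^*\alpha_\varphi$ satisfies $\gamma_{n-a}\neq0$.

The cohomology of $X_1\times X_2$ is a semisimple representation of $H(\A_f)$, and this group preserves the K\"unneth and Hodge decompositions. So there are cohomological automorphic representations $\sigma_i$ of $G_i(\A)$ such that the $\sigma_{1,f}\boxtimes\sigma_{2,f}$-isotypic component $\gamma'$ of $\gamma$ satisfies $\gamma'_{n-a}\ne0$.

\emph{Step 2: the local components.} The map that sends a vector of $\pi_f$ to this isotypic component of its restriction is $H(\A_f)$-equivariant, and it is non-zero on $\varphi$. This has three consequences.
\begin{enumerate}[label=(\alph*)]
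\item For $v\in S$ we have $\sigma_{1,v}\cong\sigma_{2,v}\cong\rho_v$, since $\varphi_v$ generates $\rho_v\boxtimes\rho_v$.
\item Both $\sigma_i$ are spherical at $u$ and at $u_1$. Moreover, $f$ is non-zero at the Satake parameter of $\sigma_{1,u}$, and $\delta$ is non-zero at that of $\sigma_{1,u_1}$. Indeed, $\varphi_u$ arises from the unit of the spherical Hecke algebra by applying the Hecke operator $\varphi_u$ on the first factor, and the same holds at $u_1$.
\item By Lemma \ref{lem:local}(ii), we have $\sigma_{1,v}\cong\sigma_{2,v}$ for $v=u_1$ and for almost all $v$ that split in $E$.
\end{enumerate}

\emph{Step 3: the global parameters.} Let $\psi_i$ be the parameter of $\sigma_i$. A summand with $d_k\ge2$ would give two eigenvalues with ratio $q_{u_1}$ in the Satake parameter at $u_1$. By (b) and (c), this does not happen for either $i$. So Theorem \ref{thm:odd}(ii) applies. By (a), the local parameter at $v_1$ is irreducible. Hence $\psi_i$ is a single self-dual cuspidal representation $\Pi_i$ of $\GL_{n+1}(\A)$. We put $\Pi=\Pi_1$. It satisfies conditions (ii) and (iii) of Theorem \ref{thm:main}, and $f$ is non-zero at its Satake parameter at $u$.

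The base change of $\Pi_i$ to $E$ is cuspidal, because $v_1$ splits in $E$. It is also conjugate self-dual and regular algebraic. By \cite{Ca} and Clozel's purity lemma, it is tempered at all places, and so is $\Pi_i$. Thus $\sigma_{i,v_0}$ is tempered and cohomological, so it has cohomology only in the middle degree. The same applies to every cohomological representation with finite part $\sigma_{i,f}$. We conclude that
\[
\gamma'\in H^n(X_1)[\Pi_1]\otimes H^n(X_2)[\Pi_2].
\]

Let $a_v(\Pi_i)$ be the trace of the Satake parameter. By temperedness, the partial Rankin--Selberg $L$-functions satisfy
\[
\log L(s,\Pi_1\times\Pi_i)+\log L(s,\Pi_1\times\Pi_i\otimes\eta)
=2\sum_{v\text{ split}}\frac{a_v(\Pi_1)a_v(\Pi_i)}{q_v^{s}}+O(1)
\]
as $s\to1^+$. By (c), the right-hand side is independent of $i$ up to a bounded term. For $i=1$ the left-hand side tends to infinity, since the first $L$-function has a pole at $s=1$ and the second does not vanish there. So one of the two $L$-functions with $i=2$ has a pole at $s=1$. By \cite{JS}, either $\Pi_2\cong\Pi$ or $\Pi_2\cong\Pi\otimes\eta$.

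In the second case, we compose $\eta$ with the spinor norm of $G_2(\A)$. At a small enough level, this gives a locally constant function on $X_2$ with values $\pm1$. Multiplication by this function preserves the rational Hodge structure, and it multiplies Satake parameters by $\eta$. We replace $\gamma'$ by its product with this function. In both cases we then have
\[
\gamma'\in H^n(X_1)[\Pi]\otimes H^n(X_2)[\Pi],\qquad\gamma'_{n-a}\neq0.
\]

\emph{Step 4: descent to $\QQ$.} Let $\mathcal H$ be the complex span of the Hodge classes in $H^{2n}(X_1\times X_2,\QQ)$. By Theorem \ref{thm:ikeda}, we have $\gamma\in\mathcal H$. The space $\mathcal H$ is stable under $H(\A_f)$ and under the multiplication used in Step 3. Hence $\gamma'\in\mathcal H$.

Fix levels at which $\gamma'$ is defined. The class $\gamma'$ lies in $H^n\otimes H^n$. It is killed by $T\otimes1-1\otimes T$ for all rational Hecke operators $T$ outside a finite set of places. These conditions are linear and defined over $\QQ$. So $\gamma'$ is a complex linear combination of Hodge classes $\xi$ that satisfy them.

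By Poincar\'e duality, each $\xi$ defines a morphism of rational Hodge structures from $H^n(X_1,\QQ)$ to $H^n(X_2,\QQ)$. The operators $T$ are self-adjoint for the cup product, because $-1$ lies in the Weyl group of $\SO_N$. Therefore each $\xi$ is a Jacquet--Langlands morphism. For the same reason, the pairing between $H^{a,n-a}(X_1)[\Pi]$ and $H^{n-a,a}(X_1)[\Pi]$ is perfect. Since $\gamma'_{n-a}\neq0$, the map defined by $\gamma'$ is non-zero on $H^{a,n-a}(X_1)[\Pi]$. The same then holds for at least one $\xi$.
\end{proof}

\subsection{The proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:periods}]
Let $\xi$ be a Jacquet--Langlands morphism that is non-zero on $H^{n,0}(X_1)[\Pi]$. The Hodge structure $H^n(X_1,\QQ)$ is polarizable, and the spherical Hecke operators generate a semisimple algebra of its endomorphisms. So $\ker\xi$ has a complement $M$ that is a Hodge substructure and is stable under the Hecke operators at almost all places. Choose a non-zero $\omega_1\in M_\CC\cap H^{n,0}(X_1)[\Pi]$, and put $\omega_2=\xi(\omega_1)$. The map $\xi$ is an isomorphism from $M$ onto a Hodge substructure of $H^n(X_2,\QQ)$. It therefore maps $T(\omega_1)$ isomorphically onto $T(\omega_2)$. The periods of $\omega_i$ are the values at $\omega_i$ of the rational linear forms on $T(\omega_i)$, so the two sets of periods agree.
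\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:special}]
Let $Z\subset X_1\times X_2$ be an irreducible subvariety of dimension~$n$. Its action on $H^{n,0}(X_1)$ is given by the integrals $\int_Z\omega_1\wedge\bar\omega_2$, where $\omega_i$ is a holomorphic $n$-form on $X_i$. These vanish unless $Z$ dominates a component of each factor.

Suppose that $Z$ is special and dominates a component of each factor. Let $M$ be the derived group of its Shimura datum. Then $M$ surjects onto each of the $\QQ$-simple adjoint groups $\Res_{F/\QQ}G_i$. It is not their whole product, since $\dim Z=n$. By Goursat's lemma, it is the graph of an isomorphism between them. This isomorphism induces an automorphism of~$F$. That automorphism fixes the unique non-compact real place $v_0$, so it is the identity. Hence $G_1\cong G_2$ over $F$, contrary to the assumption. Thus every special subvariety of dimension $n$ acts as zero on $H^{n,0}(X_1)$.
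\end{proof}

\end{document}
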